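\documentclass[a4paper,11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ve}{\varepsilon}
\newcommand{\lo}{\longrightarrow}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\gr}{gr}

\title{\bf Formal fibres and the Cohen structure theorem\\ for Henselian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Abstract}

We determine to what extent the formal fibres of a Henselian local ring $R$ make it a homomorphic image of a Gorenstein or of a regular ring. It is shown that $R$ has a dualizing complex, and so is an image of a Gorenstein local ring, if and only if its formal fibres are Gorenstein.

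If $R$ is excellent and has dimension at most one or cardinality at most $\aleph_1$, we prove that it is an image of a regular local ring. Both bounds are sharp: there is a counterexample of dimension two and cardinality $\aleph_2$. There is also one whose completion is $k[[x,y,z]]/(xz)$, and one which is a domain.

As a consequence, the assertion that every excellent Henselian local ring with residue field $\mathbb C$ is an image of a regular local ring is equivalent to the continuum hypothesis.

\bigskip\noindent{\bf Key words and phrases.} Formal fibres, dualizing complexes, Cousin complexes, Henselian rings, excellent rings, Cohen structure theorem.

\medskip\noindent{\bf 2020 Mathematics Subject Classification.} 13F40; 13J15; 13D09; 13D03; 03E50.

\chapter*{Introduction}

By Cohen's structure theorem, a complete local ring is a homomorphic image of a regular local ring. Many results on local cohomology and on Cousin complexes need a presentation of this kind, by a regular, a Gorenstein or a Cohen--Macaulay ring. One would therefore like to read off its existence from the ring itself.

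In the Cohen--Macaulay case the formal fibres give the answer. The following combines work of Kawasaki \cite{K1,K2} with work of Dibaei and Jafari \cite{DJ}, which is presented in Jafari's thesis \cite{J}. Another characterization is due to N.~T.~Cuong and D.~T.~Cuong \cite{CC}.

\medskip\noindent{\bf Theorem 1.} \cite[Corollary 1.2]{K1}, \cite[Corollary 4.2.3]{J}. For a local ring $R$ the following are equivalent.
\begin{itemize}
\item[(i)] $R$ is universally catenary and has Cohen--Macaulay formal fibres.
\item[(ii)] For every prime $\fp$, the Cousin complex of $R/\fp$ has finitely generated cohomology.
\item[(iii)] $R$ is a homomorphic image of a Cohen--Macaulay local ring.
\end{itemize}

The study of finite Cousin complexes grew out of the Gorenstein case. In 1998, Dibaei and Tousi \cite{DT} identified the dualizing complex of an $(S_2)$ local ring, when there is one, with the Cousin complex of the canonical module. In 2002, Kawasaki settled a conjecture of Sharp as follows.

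\medskip\noindent{\bf Theorem 2.} \cite[Corollary 1.4]{K1}. A local ring has a dualizing complex if and only if it is a homomorphic image of a Gorenstein local ring.

\medskip
Such a ring has Gorenstein formal fibres. The converse fails, as Ogoma \cite{O} and Nishimura \cite{N} showed, and Nishimura's ring is even excellent. For Henselian rings the situation is better, by a theorem of Hinich which rests on Artin approximation.

\medskip\noindent{\bf Theorem 3.} \cite{Hi}. An excellent Henselian local ring has a dualizing complex.

\medskip
Theorem 3 assumes regular fibres and yields only a Gorenstein presentation. The true analogues of Theorem 1 would be the following.

\medskip\noindent{\bf Question 4.} Let $R$ be a Henselian local ring.
\begin{itemize}
\item[(a)] If its formal fibres are Gorenstein, is $R$ an image of a Gorenstein ring?
\item[(b)] If its formal fibres are geometrically regular, that is, if $R$ is excellent, is $R$ an image of a regular ring?
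\end{itemize}

Gabber proved that $F$-finite rings are images of regular rings \cite[Remark 13.6]{Ga}, which gives (b) for such rings. Heitmann and Jorgensen \cite{HJ} proved that a one-dimensional complete intersection domain is an image of a regular local ring, and found a three-dimensional one which is not. We know of no earlier answer to (a) or (b) in general. The purpose of this paper is to answer both.

After the preliminaries of Chapter 1, we treat (a) in Chapter 2.

\medskip\noindent{\bf Theorem A.} A Henselian local ring is a homomorphic image of a Gorenstein local ring if and only if its formal fibres are Gorenstein.

\medskip
The proof lifts a dualizing complex from $R/tR$ to the $t$-adic completion and brings it down to $R$ by a theorem of Elkik. Lifting results of this kind go back to Faltings \cite{F} and Ogoma \cite{O}, and Lyu \cite{L} proves one for arbitrary ideals. We include proofs of the two cases we need.

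Chapter 3 contains the positive half of the answer to (b). It holds in every characteristic.

\medskip\noindent{\bf Theorem B.} Let $R$ be an excellent Henselian local ring with $\dim R\le1$ or $|R|\le\aleph_1$. Then $R$ is a homomorphic image of an excellent Henselian regular local ring.

\medskip
Here we write $R=P/I$ with $P$ a polynomial ring in infinitely many variables, and show that $I/I^2$ is a direct sum of finitely generated modules. This allows us to cut $P$ down to a Noetherian ring without losing regularity.

In Chapter 4 we show that neither bound can be raised.

\medskip\noindent{\bf Theorem C.} Let $k$ be a field of characteristic zero and of transcendence degree at least $\aleph_2$ over $\Q$. There is a two-dimensional excellent Henselian local ring of cardinality $|k|$, with residue field $k$, which is not a homomorphic image of any regular ring. There are also such rings, with no bound on the cardinality, which are hypersurfaces, or domains of dimension four.

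\medskip
The examples are made by twisting a square-zero extension with a derivation, an idea of Ferrand and Raynaud \cite{FR}. The counting argument is the one behind Kuratowski's characterization of the alephs \cite{Ku}. Theorems B and C together show that (b), for rings with residue field $\mathbb C$, is equivalent to the continuum hypothesis (Corollary \ref{CH}). This recalls Osofsky's theorem on the projective dimension of fields of rational functions \cite{Os}.

\chapter{Preliminaries}

All rings are commutative. Local rings and regular rings are Noetherian unless the contrary is stated. For a local ring $(R,\fm,k)$, the completion is $\wh R$ and the Henselization is $R^h$. An \emph{\'etale neighbourhood} of $R$ is a localization of an \'etale $R$-algebra at a prime over $\fm$ with residue field $k$. The ring $R^h$ is the filtered union of these.

\section{Formal fibres}

The formal fibres of $R$ are the fibres of $R\to\wh R$. A homomorphism of Noetherian rings is \emph{regular} if it is flat with geometrically regular fibres. A local ring is \emph{quasi-excellent} if $R\to\wh R$ is regular. In that case every finitely generated $R$-algebra has closed singular locus. For Henselian local rings, quasi-excellent and excellent mean the same \cite[Expos\'e I]{ILO}.

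We use the following from \cite[Theorems 23.4, 32.1, 32.2]{M}.
\begin{itemize}
\item The target of a flat local homomorphism is Gorenstein if and only if the source and the closed fibre are.
\item If $\psi\varphi$ is regular and $\psi$ is faithfully flat, then $\varphi$ is regular.
\item Quasi-excellence descends along regular local homomorphisms.
\end{itemize}

\begin{thm}\label{rot}
Let a local ring $R$ be $\fa$-adically complete. If $R/\fa$ is excellent and Henselian, so is $R$.
\end{thm}

The Henselian property is elementary, and quasi-excellence is a theorem of Rotthaus \cite{Ro}. Note that $\fa$ may be nilpotent.

\begin{thm}[{\cite[Th\'eor\`eme 3]{E}}]\label{elk}
Let $R$ be a Henselian local ring, $t\in\fm$, and $R'$ the $t$-adic completion of $R$. Every finitely generated projective $R'_t$-module has the form $M\otimes_RR'$ for a finitely generated $R_t$-module $M$.
\end{thm}

\section{Dualizing complexes}

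A dualizing complex is a bounded complex $J$ of injective modules, with finitely generated cohomology, such that $M\to\Hom(\Hom(M,J),J)$ is a quasi-isomorphism for all finitely generated $M$. We also use the term for complexes quasi-isomorphic to such a $J$.

Dualizing complexes localize. Over a Gorenstein local ring they are the shifts of the ring. A local ring which has one has Gorenstein formal fibres and an open Gorenstein locus \cite[Chapter V]{Ha}.

\begin{prop}[{\cite[V.3.4]{Ha}}]\label{crit}
A bounded complex $K$ with finitely generated cohomology over $(R,\fm,k)$ is dualizing if and only if $\RHom_R(k,K)$ is a shift of $k$.
\end{prop}

\section{Andr\'e--Quillen homology and Mittag-Leffler modules}

For a homomorphism $A\to B$ of arbitrary rings and a $B$-module $M$, let $D_n(B/A,M)$ denote Andr\'e--Quillen homology. We need the following facts \cite{A}.
\begin{itemize}
\item $D_0(B/A,M)=\Omega_{B/A}\otimes M$. If $B=A/I$, then $D_1(B/A,M)=I/I^2\otimes M$.
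\item Maps $A\to B\to C$ give the Jacobi--Zariski exact sequence
\[
\cdots\to D_{n+1}(C/B,M)\to D_n(B/A,M)\to D_n(C/A,M)\to D_n(C/B,M)\to\cdots.
\]
\item $D_n(B/A,-)=0$ for $n\ge1$ if $B$ is a polynomial ring over $A$, or if $A\to B$ is regular.
\item $D_2(k/R,k)$ is finite dimensional for a local ring $(R,\fm,k)$.
\end{itemize}

A submodule is \emph{pure} if the inclusion stays injective after tensoring with any module. Of Mittag-Leffler modules we need only the next statement; see \cite[Seconde partie]{RG} and \cite[Commutative Algebra]{St}.

\begin{thm}\label{ML}
Over a Noetherian ring $R$ the following hold.
\begin{itemize}
\item[\rm(i)] Pure submodules of direct sums of finitely generated modules, and more generally of Mittag-Leffler modules, are Mittag-Leffler.
\item[\rm(ii)] The Mittag-Leffler property and projectivity descend along faithfully flat maps.
\item[\rm(iii)] A countably generated Mittag-Leffler module is a direct summand of a direct sum of finitely generated modules. If it is flat, it is projective.
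\item[\rm(iv)] A flat module has projective dimension at most $\dim R$.
\end{itemize}
\end{thm}

Projective modules over a local ring are free. Over a Henselian local ring, finitely generated indecomposable modules have local endomorphism rings. So the theorem of Crawley, J\'onsson and Warfield \cite{W} gives the following.

\begin{thm}\label{KS}
Over a Henselian local ring, a direct summand of a direct sum of finitely generated modules is itself a direct sum of finitely generated modules.
\end{thm}

\chapter{Homomorphic images of Gorenstein rings}

This chapter proves Theorem A. In the first section we lift dualizing complexes term by term. In the second we descend them.

\section{Lifting dualizing complexes}

\begin{lem}\label{sq}
Let $R$ be local, let $I$ be an ideal with $I^2=0$, and let $\bar J$ be a dualizing complex of injective modules over $\bar R=R/I$. Then $R$ has a dualizing complex $J$ of injective modules, nonzero in the same degrees, with $(0:_JI)=\bar J$.
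\end{lem}

\begin{proof}
Let $J^n$ be the injective envelope of $\bar J^n$ over $R$. Then $(0:_{J^n}I)=\bar J^n$. Put $Q=\Hom_{\bar R}(I,\bar J)$. Applying $\Hom_R(-,J^n)$ to $0\to I\to R\to\bar R\to0$ gives an exact sequence
\[
0\lo\bar J^n\lo J^n\overset{\pi}{\lo}Q^n\lo0 .
\]
Extend the differentials $\bar d$ of $\bar J$ to maps $d:J^n\to J^{n+1}$. Then $\pi d=d_Q\pi$. Hence $dd$ vanishes on $\bar J$ and has image in $\bar J$, so that $dd=o\pi$ for maps $o:Q^n\to\bar J^{n+2}$.

Computing $ddd$ in two ways gives $\bar do=od_Q$. Thus $o$ is a $2$-cocycle of $\Hom_{\bar R}(Q,\bar J)$. This complex is quasi-isomorphic to the module $I$, so $o=\bar dh+hd_Q$ for some maps $h:Q^n\to\bar J^{n+1}$. Now $(d-h\pi)^2=0$, and we take $d-h\pi$ as the differential of $J$.

The exact sequence of complexes $0\to\bar J\to J\to Q\to0$ shows that $J$ has finitely generated cohomology. As $\Hom_R(k,J)=\Hom_{\bar R}(k,\bar J)$, Proposition \ref{crit} applies.
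\end{proof}

\begin{lem}\label{adic}
Let $t\in\fm$ be a non-zero-divisor of a $t$-adically complete local ring $R$. If $R/tR$ has a dualizing complex, so does $R$.
\end{lem}

\begin{proof}
Lemma \ref{sq} gives dualizing complexes $J_1\subseteq J_2\subseteq\cdots$ over the rings $R/t^nR$, with $J_n=(0:_{J_{n+1}}t^n)$. The terms of $J_{n+1}$ are injective over $R/t^{n+1}R$, where the annihilator of $t$ is generated by $t^n$. Hence $tJ_{n+1}=J_n$.

Let $K$ be the bounded complex of all sequences $(x_n)$ with $x_n\in J_n$ and $tx_{n+1}=x_n$. Then $t$ is injective on $K$. The projection $K\to J_n$ is onto. Its kernel is $t^nK$, for if $x_n=0$ then $x=t^nx'$ with $x'_j=x_{j+n}\in J_j$. So $K/t^nK=J_n$, and the terms of $K$ are $t$-adically complete.

The module $H^i(K)/tH^i(K)$ embeds in $H^i(J_1)$, so it is generated by the classes of finitely many cocycles $z_1,\dots,z_r$. Every cocycle can then be written as $\sum a_jz_j+db+tz'$ with $z'$ a cocycle. Repeating this with $z'$, and summing the resulting $t$-adic series, we see that the $z_j$ generate $H^i(K)$. Finally,
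\[
\RHom_R(k,K)\cong\RHom_{R/tR}(k,K/tK)[-1],
\]
and $K$ is dualizing by Proposition \ref{crit}.
\end{proof}

\section{Henselian rings}

\begin{thm}\label{thmA}
For a Henselian local ring $R$ the following statements are equivalent.
\begin{itemize}
\item[\rm(i)] All formal fibres of $R$ are Gorenstein.
\item[\rm(ii)] $R$ has a dualizing complex.
\item[\rm(iii)] $R$ is a homomorphic image of a Gorenstein local ring.
\end{itemize}
\end{thm}

\begin{proof}
By Theorem 2 and Section 1.2, only (i)$\Rightarrow$(ii) needs proof. We use induction on $\dim R$, the artinian case being clear. The hypotheses pass to quotients of $R$. By repeated use of Lemma \ref{sq}, we may assume that $R$ is reduced and of positive dimension.

Let $\fq_1,\dots,\fq_r$ be the minimal members of the non-Gorenstein locus of $\wh R$. If $\fq_i\cap R$ were a minimal prime of $R$, then $\wh R_{\fq_i}$ would be a local ring of a formal fibre, contrary to (i). By prime avoidance there is a non-zero-divisor $t\in\fm$ which lies in every $\fq_i$. Thus $\wh R_t$ is Gorenstein.

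Let $R'$ be the $t$-adic completion of $R$. By induction $R'/tR'=R/tR$ has a dualizing complex. So $R'$ has one, say $K'$, by Lemma \ref{adic}.

The map $R'\to\wh R$ is faithfully flat, whence $R'_t$ is Gorenstein. Therefore $K'_t$ has projective cohomology modules, and it is the direct sum of their shifts. By Theorem \ref{elk}, $K'_t\cong M\otimes_RR'$ for a bounded complex $M$ of $R_t$-modules.

Consider the triangle
\[
L\lo K'\lo K'_t\overset{\partial}{\lo}L[1]
\]
over $R'$. The cohomology of $L$ is $t$-power torsion, so the multiplication map $L\otimes_RR'\to L$ is a quasi-isomorphism. Let $\theta:M\to L[1]$ be the composite of $M\to K'_t$ with $\partial$. Complete it to a triangle $L\to K\to M\to L[1]$ over $R$. Under the above identifications $\theta\otimes R'$ is $\partial$. Hence $K\otimes_RR'\cong K'$.

By faithful flatness, $K$ has bounded and finitely generated cohomology, and $\RHom_R(k,K)\cong\RHom_{R'}(k,K')$. So $K$ is dualizing by Proposition \ref{crit}.
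\end{proof}

\begin{cor}
A local ring has Gorenstein formal fibres if and only if one of its \'etale neighbourhoods is a homomorphic image of a Gorenstein local ring.
\end{cor}

\begin{proof}
Let $R_1$ be $R^h$ or an \'etale neighbourhood of $R$. The fibres of $R\to R_1$ are finite products of fields, and $\wh R_1=\wh R$. So the formal fibres of $R$ are Gorenstein exactly when those of $R_1$ are. This proves the ``if'' part.

Conversely, $R^h$ has a dualizing complex by Theorem \ref{thmA}. Represent it by a bounded complex of finitely generated modules. This is extended from some \'etale neighbourhood, where it is dualizing by Proposition \ref{crit}. Now apply Theorem 2.
\end{proof}

Together with \cite[2.4]{DT}, Theorem \ref{thmA} also gives the following.

\begin{cor}
A Henselian $(S_2)$ local ring has Gorenstein formal fibres if and only if it has a canonical module whose unaugmented Cousin complex is a dualizing complex.
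\end{cor}

\chapter{Homomorphic images of regular rings}

The aim here is Theorem B. For a ring $R$, let $P_R=\Z[X_r:r\in R]$, and let $I_R$ be the kernel of the map $P_R\to R$ given by $X_r\mapsto r$. We call
\[
N_R=I_R/I_R^2=D_1(R/P_R,R)
\]
the \emph{conormal module} of $R$. It is functorial in $R$ and commutes with directed unions.

\section{The conormal module}

We begin with the criterion on which the chapter depends.

\begin{prop}\label{emb}
Let $(R,\fm,k)$ be a local ring such that $N_R$ is a direct sum of finitely generated modules. Then $R\cong A/\fa$, where $A$ is an $\fa$-adically complete regular local ring and $\fa\subseteq\fm_A^2$.
\end{prop}

\begin{proof}
Write $P=P_R$ and $I=I_R$, and let $\fM\subset P$ be the preimage of $\fm$. The maps $P\to R\to k$ give an exact sequence
\[
D_2(k/R,k)\lo N_R\otimes k\lo\fM/\fM^2 .
\]
So the second map has a finite dimensional kernel. Hence $N_R=N\oplus N'$, where $N$ is finitely generated, $N'$ is a direct sum of finitely generated modules, and $N'\otimes k\to\fM/\fM^2$ is injective.

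Choose minimal generators of each summand of $N'$ and lift them to elements $f_\lambda\in I$. The $f_\lambda$ generate $N'$ and are linearly independent in $\fM/\fM^2$. Put
\[
Q=P/(f_\lambda)_\lambda,\qquad \bar I=IQ,\qquad \bar\fM=\fM Q,\qquad A=\varprojlim Q/\bar I^n .
\]

We first show that $A$ is Noetherian. The module $\bar I/\bar I^2\cong N$ is generated by the classes of finitely many elements $a_1,\dots,a_r$. Let $\fa=(a_1,\dots,a_r)A$. An element of $\Ker(A\to Q/\bar I^n)$ is a convergent series of monomials of degree at least $n$ in the $a_i$, so it lies in $\fa^n$. Thus $A/\fa^n=Q/\bar I^n$ for all $n$. So $A$ is complete with respect to the finitely generated ideal $\fa$, and $A/\fa=R$. It follows that $A$ is Noetherian and local. Moreover $A/\fm_A^n=Q/\bar\fM^n$.

Next we show that $A$ is regular. Let $P_0\subset P$ be the polynomial ring in a finite set of the variables, localized at its intersection with $\fM$. It is a regular local ring. Finitely many of the $f_\lambda$ lying in $P_0$ form part of a regular system of parameters, because a linear relation among them would persist in $\fM/\fM^2$. So the quotient of $P_0$ by them is regular.

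The ring $Q_{\bar\fM}$ is the filtered colimit of these quotients along local homomorphisms. For each of them the associated graded ring is the symmetric algebra of its part of degree one. This property passes to the colimit. So $\gr_{\fm_A}A=\gr_{\bar\fM}Q$ is a symmetric algebra over $k$, and $A$ is regular.

If $\fa\not\subseteq\fm_A^2$, divide $A$ by an element of $\fa\setminus\fm_A^2$. After finitely many such steps $\fa\subseteq\fm_A^2$.
\end{proof}

The formal fibres enter through the next result.

\begin{prop}\label{mlr}
Let $R$ be a quasi-excellent local ring. Then $N_R$ is Mittag-Leffler, and the differential $N_R\otimes k\to\Omega_{P_R/\Z}\otimes k$ has a finite dimensional kernel.
\end{prop}

\begin{proof}
Write $\wh R=S/J$, where $S$ is a power series ring over a field of characteristic zero or over a Cohen ring. Then $\Z\to S$ is regular. Lift $P_R\to\wh R$ to a map $P_R\to S$. This map and the differential give
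\[
\varphi:N_R\otimes\wh R\lo J/J^2\ \oplus\ (\Omega_{P_R/\Z}\otimes\wh R).
\]
Let $M$ be an $\wh R$-module. The kernel of the second component of $\varphi\otimes M$ is $D_1(R/\Z,M)$. On this kernel the first component is the composite
\[
D_1(R/\Z,M)\lo D_1(\wh R/\Z,M)\lo D_1(\wh R/S,M)=J/J^2\otimes M .
\]
Both arrows are injective, because $D_2(\wh R/R,M)=0$ and $D_1(S/\Z,M)=0$.

Taking $M=k$ gives the second assertion. Since $M$ is arbitrary, $\varphi$ is a pure embedding into a direct sum of finitely generated modules. The first assertion follows from Theorem \ref{ML}(i) and (ii).
\end{proof}

\begin{lem}\label{rel}
Let $R'\subseteq R''$ be a regular inclusion of local rings. Then $N_{R'}\otimes R''$ is a pure submodule of $N_{R''}$. The quotient is free in each of the following cases:
\begin{itemize}
\item[\rm(a)] $R''$ is countable;
\item[\rm(b)] $\dim R''\le1$;
\item[\rm(c)] $\Omega_{R''/R'}=0$.
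\end{itemize}
\end{lem}

\begin{proof}
Put $Q=R'\otimes_{P_{R'}}P_{R''}=R'[X_r:r\in R''\setminus R']$. Let $W=D_1(R''/Q,R'')$, and let $M$ be an $R''$-module. The Jacobi--Zariski sequence of $R'\to Q\to R''$ gives $D_2(R''/Q,M)=0$ and an exact sequence
\[
0\lo W\otimes M\lo\Omega_{Q/R'}\otimes M\lo\Omega_{R''/R'}\otimes M\lo0 .
\]
As $P_{R''}$ is free over $P_{R'}$, we have $D_1(Q/P_{R''},M)=N_{R'}\otimes M$. So the sequence of $P_{R''}\to Q\to R''$ reads
\[
0\lo N_{R'}\otimes M\lo N_{R''}\otimes M\lo W\otimes M\lo0 .
\]
This proves purity, and shows that the quotient is $W$.

By the first sequence, $W$ is a pure submodule of a free module, with flat quotient $\Omega_{R''/R'}$. Hence $W$ is flat and Mittag-Leffler. It is projective by Theorem \ref{ML}(iii) in case (a), and by Theorem \ref{ML}(iv) in case (b). Case (c) is clear.
\end{proof}

\section{Rings of small dimension or cardinality}

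To apply Lemma \ref{rel} we need many regular inclusions. They come from a closure argument of L\"owenheim--Skolem type.

\begin{lem}\label{LS}
Let $R$ be a quasi-excellent local ring. There is a family of subrings of $R$, called \emph{admissible}, with the following properties.
\begin{itemize}
\item[\rm(i)] A subset $X$ of $R$ lies in an admissible subring of cardinality at most $\max(|X|,\aleph_0)$. Directed unions of admissible subrings are admissible.
\item[\rm(ii)] An admissible subring $R'$ is a quasi-excellent local ring, and $R'\to R$ is local and regular. If $R$ is Henselian, so is $R'$.
\end{itemize}
\end{lem}

\begin{proof}
Make the following choices once and for all.
\begin{itemize}
\item[(1)] To each unit of $R$ attach its inverse.
\item[(2)] To each tuple $(a_1,\dots,a_n)$ attach the entries of a finite set of generators of its module of relations.
\item[(3)] To each finite list $g$ of polynomials in $R[Y_1,\dots,Y_n]$ attach the coefficients of a finite set of generators of the radical ideal which defines the singular locus of $R[Y]/(g)$.
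\item[(4)] If $R$ is Henselian, then to each monic polynomial $f$, and each $a$ which is a simple root of $f$ modulo $\fm$, attach the root of $f$ congruent to $a$.
\end{itemize}
Call a subring admissible if it contains everything attached to data defined over it. Each rule attaches finitely many elements to finitely many, so (i) holds.

Let $R'$ be admissible. By (1), it has the unique maximal ideal $\fm\cap R'$. By (2) and the equational criterion, $R$ is flat over $R'$, hence faithfully flat. So $R'$ is Noetherian. By (4), it is Henselian if $R$ is.

Let $L$ be a finite extension of the residue field of $R'$ at some prime. Then $L$ is the fraction field of a domain $B'=R'[Y]/(g)$. Put $B=B'\otimes_{R'}R$, which contains $B'$. By (3), the radical ideal $\mathfrak s$ of the singular locus of $B$ is generated by elements of $B'$.

If $\mathfrak s=0$, then $B$ is reduced and singular at its minimal primes, which is absurd. So $B_f$ is regular for some nonzero $f\in B'$. Its localization $L\otimes_{R'}R$ is regular too. Thus $R'\to R$ is regular, and $R'$ is quasi-excellent by descent.
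\end{proof}

\begin{prop}\label{dec}
Let $R$ be a quasi-excellent local ring with $\dim R\le1$ or $|R|\le\aleph_1$. Then $N_R$ is a direct summand of a direct sum of finitely generated modules.
\end{prop}

\begin{proof}
Let $R_0$ be a countable admissible subring. By Lemma \ref{rel} and Proposition \ref{mlr}, the countably generated module $G=N_{R_0}\otimes R$ is Mittag-Leffler. By Theorem \ref{ML}(iii), it is enough to show that $N_R$ is the direct sum of $G$ and a free module.

If $\dim R\le1$, this follows from Lemma \ref{rel}(b).

If $|R|\le\aleph_1$, write $R$ as the union of a continuous increasing chain $(R_\alpha)_{\alpha<\omega_1}$ of countable admissible subrings, starting from $R_0$. The inclusions $R_\alpha\subseteq R_{\alpha+1}$ are regular, since $R$ is faithfully flat over $R_{\alpha+1}$. The modules $N_{R_\alpha}\otimes R$ form a continuous chain with union $N_R$. By Lemma \ref{rel}(a), each is a direct summand of the next with a free complement. Hence $N_R$ is the direct sum of $G$ and these complements.
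\end{proof}

We can now prove Theorem B in a more precise form.

\begin{thm}\label{thmB}
Let $R$ be an excellent Henselian local ring with $\dim R\le1$ or $|R|\le\aleph_1$. Then $R\cong A/\fa$, where $A$ is an $\fa$-adically complete, excellent, Henselian regular local ring and $\fa\subseteq\fm_A^2$.
\end{thm}

\begin{proof}
By Proposition \ref{dec} and Theorem \ref{KS}, $N_R$ is a direct sum of finitely generated modules. Apply Proposition \ref{emb} and Theorem \ref{rot}.
\end{proof}

With Lemma \ref{LS}, this gives a statement in which no bound appears.

\begin{cor}
Every excellent Henselian local ring $R$ is a directed union of local subrings $R'$ such that $R'\to R$ is regular and $R'$ is a homomorphic image of an excellent regular local ring.
\end{cor}

For rings which are not Henselian, an \'etale neighbourhood suffices.

\begin{cor}
A quasi-excellent local ring $R$ with $\dim R\le1$ or $|R|\le\aleph_1$ has an \'etale neighbourhood which is a homomorphic image of a regular local ring.
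\end{cor}

\begin{proof}
By Proposition \ref{dec} and Theorem \ref{KS}, $N_R\otimes R^h=\bigoplus G_i$ with each $G_i$ finitely generated. By Proposition \ref{mlr}, for all but finitely many $i$ the map from $G_i$ to the free module $\Omega_{P_R/\Z}\otimes R^h$ is injective modulo the maximal ideal. Such a $G_i$ is free.

So $N_R\otimes R^h$ has a finitely generated submodule $H$ with free quotient. The inclusion of $H$ is extended from a map $H_1\to N_R\otimes R_1$ over some \'etale neighbourhood $R_1$. By faithfully flat descent, this map is injective with projective cokernel. By Lemma \ref{rel}(c), $N_{R_1}$ is then the direct sum of $H_1$ and a free module. Proposition \ref{emb} applies to $R_1$.
\end{proof}

\chapter{Rings which are not images of regular rings}

In this chapter $k$ is a field of characteristic zero, and $T$ is a transcendence basis of $k$ over $\Q$. We assume that $|T|\ge\aleph_2$.

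For $\Sigma\subseteq T$, let $k_\Sigma$ be the algebraic closure of $\Q(\Sigma)$ in $k$. For $u\in T$, let $\partial_u$ be the derivation $\partial/\partial u$ of $k$. It maps every $k_\Sigma$ into itself, and it kills $k_\Sigma$ when $u\notin\Sigma$.

\section{A derivation which does not lift}

For $s\in T$ put
\[
e_s=\exp(sy+s^2x)\in k[[x,y]].
\]

\begin{lem}\label{ringA}
There is an excellent Henselian regular local ring $A$ of cardinality $|k|$ such that:
\begin{itemize}
\item[\rm(i)] $k[x,y]\subset A\subset k[[x,y]]=\wh A$, and $e_s\in A$ for all $s\in T$;
\item[\rm(ii)] every element of $A$ lies in $k_\Sigma[[x,y]]$ for some finite $\Sigma\subset T$.
\end{itemize}
\end{lem}

\begin{proof}
Let $A^\sharp$ be the union of the rings $k_\Sigma[[x,y]]$ with $\Sigma$ finite. It is Henselian and has maximal ideal $(x,y)A^\sharp$. The ring $k[[x,y]]$ is faithfully flat over each $k_\Sigma[[x,y]]$, hence over $A^\sharp$. So $A^\sharp$ is Noetherian. It contains $k[x,y]$, so it has completion $k[[x,y]]$ and is regular. It is stable under $\partial/\partial x$ and $\partial/\partial y$. By the Jacobian criterion \cite[Theorem 102]{M0}, it is excellent.

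Let $A$ be an admissible subring of $A^\sharp$ of cardinality $|k|$ which contains $k[x,y]$ and all the $e_s$. By faithful flatness, its maximal ideal is $(x,y)A$ and its completion is again $k[[x,y]]$. The rest follows from Lemma \ref{LS}.
\end{proof}

Put $B=A/xA$, and write $a\mapsto\bar a$ for reduction modulo $x$. The ring $B$ is a discrete valuation ring with completion $\wh B=k[[y]]$. If $K=B[1/y]$, then $\wh B/B=k((y))/K$ is a vector space over $K$.

Choose $T_0\subset T$ of cardinality $\aleph_2$, and pairwise distinct elements $u_{s,n}\in T\setminus T_0$ for $s\in T_0$ and $n\ge0$. Put
\[
\gamma_s=\sum_{n\ge0}u_{s,n}y^n\in\wh B .
\]
Exponentials $\exp(cy)$ with distinct $c\in k$ are linearly independent over $k(y)$. Hence the elements $\bar e_s=\exp(sy)$ are algebraically independent over $k(y)$. As the characteristic is zero, there is a $k(y)$-linear derivation $K\to\wh B/B$ which takes prescribed values on them. Restricting it to $B$, we obtain a derivation
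\[
\delta:B\lo\wh B/B,\qquad \delta(k[y])=0,\qquad \delta(\bar e_s)=\gamma_s+B\quad(s\in T_0).
\]

\begin{prop}\label{nolift}
There is no derivation $D:A\to\wh A/A$ which vanishes on $k[x,y]$ and is such that $D(a)$ reduces modulo $x$ to $\delta(\bar a)$ for all $a\in A$.
\end{prop}

\begin{proof}
Assume that $D$ exists. For $s\in T_0$, choose $g_s\in\wh A$ representing $D(e_s)$. After subtracting an element of $A$, we may assume that $g_s(0,y)=\gamma_s$. Choose a countable set $\Sigma(s)\subset T$ with $s\in\Sigma(s)$ and $g_s\in k_{\Sigma(s)}[[x,y]]$.

Let $T_1\subset T_0$ have cardinality $\aleph_1$. As $|T_0|=\aleph_2$, there is $t\in T_0$ which lies in no $\Sigma(s)$ with $s\in T_1$. The countable set $\Sigma(t)$ meets only countably many of the disjoint sets $\{u_{s,n}:n\ge0\}$. So there is $s\in T_1$ with
\begin{equation}\label{free}
t\notin\Sigma(s),\qquad u_{s,n}\notin\Sigma(t)\ \text{ for all }n .
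\end{equation}

Put $\mu=-(s+t)$. The exponents of $e_s$ and $e_t$ differ by $(s-t)(y-\mu x)$. Hence $e_s-e_t$ lies in $(y-\mu x)\wh A\cap A=(y-\mu x)A$. Since $D$ is $k[x,y]$-linear, we get
\[
g_s-g_t=(y-\mu x)c+a\qquad\text{with }c\in\wh A,\ a\in A .
\]
Choose a finite set $\Sigma\subset T$ containing $s$ and $t$ such that $a\in k_\Sigma[[x,y]]$.

Write $g_s(x,Yx)=\sum_nG_{s,n}(Y)x^n$, and similarly for $g_t$. Then $G_{s,n}$ is a polynomial of degree $n$ over $k_{\Sigma(s)}$ with leading coefficient $u_{s,n}$. Substituting $y=\mu x$ in the last equation gives
\[
G_{s,n}(\mu)-G_{t,n}(\mu)\in k_\Sigma\qquad\text{for all }n .
\]

Choose $n$ with $u:=u_{s,n}\notin\Sigma$. The derivation $\partial_u$ kills $k_\Sigma$, which contains $\mu$. By (\ref{free}) it also kills the coefficients of $G_{t,n}$. So $\mu$ is a root of the polynomial obtained by applying $\partial_u$ to the coefficients of $G_{s,n}$. This polynomial is monic and has coefficients in $k_{\Sigma(s)}$. But $\mu$ is transcendental over $k_{\Sigma(s)}$, because $s\in\Sigma(s)$ and $t\notin\Sigma(s)$. This is a contradiction.
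\end{proof}

\section{Applications}

The following is Theorem C.

\begin{thm}\label{thmC}
There are excellent Henselian local $k$-algebras $R_1$, $R_2$ and $R_3$ with residue field $k$, none of which is a homomorphic image of a regular ring, such that:
\begin{itemize}
\item[\rm(i)] $|R_1|=|k|$ and $\wh R_1\cong k[[x,y,z]]/(xz,z^2)$;
\item[\rm(ii)] $\wh R_2\cong k[[x,y,z]]/(xz)$;
\item[\rm(iii)] $R_3$ is a domain of dimension four.
\end{itemize}
\end{thm}

\begin{proof}
(i) Let $\wh A\oplus\wh B\ve$ be the trivial extension of $\wh A$ by $\wh B$, so that $\ve^2=x\ve=0$. Put
\[
R_1=\{a+c\ve\ :\ a\in A,\ c\in\wh B,\ c+B=\delta(\bar a)\}.
\]
As $\delta$ is a derivation, this is a subring. It contains $k[x,y]$. The principal ideal $\ve R_1=B\ve$ has square zero, and the quotient by it is $A$. So $R_1$ is a local ring of cardinality $|k|$ with completion $\wh A\oplus\wh B\ve$. It is excellent and Henselian by Theorem \ref{rot}.

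Assume that a regular ring $S$ maps onto $R_1$. We may take $S$ to be local. Let $\fp$ be the kernel of $S\to A$. Since $A$ is regular, $\fp/\fp^2$ is a free $A$-module. So the induced surjection $\fp/\fp^2\to B\ve\cong B$ lifts to a map $\psi:\fp/\fp^2\to A$, which is onto by Nakayama's lemma.

Let $E$ be the quotient of $S/\fp^2$ by $\Ker\psi$. It is a square-zero extension
\[
0\lo A\ve\lo E\lo A\lo0 .
\]
It comes with a surjection $\rho:E\to R_1$ over $A$ such that $\rho(\ve)=\ve$. The kernel of $\rho$ has square zero, and $k[x,y]$ is formally smooth over $\Q$. Hence $k[x,y]\to R_1$ lifts to $E$.

This lift splits the completed extension. So $\wh E=\wh A\oplus\wh A\ve$, and $E\cap\wh A\ve=A\ve$. For $a\in A$, choose $c\in\wh A$ with $a+c\ve\in E$, and put $D(a)=c+A$. Then $D:A\to\wh A/A$ is a well-defined derivation which vanishes on $k[x,y]$.

The completion of $\rho$ fixes $k[x,y]$ and $\ve$, so it is the map $a+c\ve\mapsto a+\bar c\ve$. As it carries $E$ into $R_1$, the class $D(a)$ reduces to $\delta(\bar a)$. This contradicts Proposition \ref{nolift}.

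(ii) Put $B_1=\{b+c\ve:b\in B,\ c\in\wh B,\ c+B=\delta(b)\}$. Then $R_1=A\times_BB_1$. The ring $B_1$ is excellent, Henselian and one-dimensional, with completion $k[[y]][\ve]/(\ve^2)$. By Theorem \ref{thmB}, $B_1=A_2/\fa$ for an $\fa$-adically complete regular local ring $A_2$ of dimension two.

By formal smoothness, $k[y]\to B_1$ lifts to $A_2$. Let $z\in A_2$ lift $\ve$. Then $\wh A_2=k[[y,z]]$ and $A_2/zA_2=B$. As $z^2\in\fa\subseteq zA_2$, the ring $A_2$ is $z$-adically complete.

Put $R_2=A\times_BA_2$. This is a local ring with completion
\[
k[[x,y]]\times_{k[[y]]}k[[y,z]]=k[[x,y,z]]/(xz).
\]
It is complete with respect to the kernel $0\times zA_2$ of $R_2\to A$. So it is excellent and Henselian by Theorem \ref{rot}. It maps onto $R_1$, and hence it is not an image of a regular ring.

(iii) The finitely generated ideal $\fm_A\otimes\fm_{A_2}$ of $A\otimes_kA_2$ has quotient $A\times_kA_2$, which is a local ring. So the completion $A'$ of $A\otimes_kA_2$ at this ideal is a Noetherian local ring. The completion of $A'$ at its maximal ideal is a power series ring in four variables over $k$. Thus $A'$ is a domain of dimension four.

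The ring $A\times_kA_2$ is a finite extension of $R_2$. Let $R_3$ be the preimage of $R_2$ in $A'$. Then $A'$ is finite over $R_3$. By the Eakin--Nagata theorem, $R_3$ is a Noetherian local domain of dimension four.

The kernel of $R_3\to R_2$ is also the kernel of $A'\to A\times_kA_2$, so $R_3$ is complete with respect to it. Hence $R_3$ is excellent and Henselian by Theorem \ref{rot}. As it maps onto $R_2$, it is not an image of a regular ring.
\end{proof}

Taking $k$ of cardinality $\aleph_2$ and comparing with Theorem \ref{thmB}, we obtain the exact thresholds.

\begin{cor}
Among the excellent Henselian local rings which are not homomorphic images of regular rings, the least dimension is two and the least cardinality is $\aleph_2$.
\end{cor}

\begin{cor}\label{CH}
The following statements are equivalent.
\begin{itemize}
\item[\rm(i)] Every excellent Henselian local ring with residue field $\mathbb C$ is a homomorphic image of a regular local ring.
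\item[\rm(ii)] Every excellent Henselian local ring with completion $\mathbb C[[x,y,z]]/(xz)$ is a homomorphic image of a regular local ring.
\item[\rm(iii)] $2^{\aleph_0}=\aleph_1$.
\end{itemize}
In particular, if ZFC is consistent, then {\rm(i)} and {\rm(ii)} are independent of it.
\end{cor}

\begin{proof}
(i)$\Rightarrow$(ii) is clear.

(ii)$\Rightarrow$(iii). If (iii) fails, then $\mathbb C$ has transcendence degree at least $\aleph_2$ over $\Q$. The ring $R_2$ of Theorem \ref{thmC} then contradicts (ii).

(iii)$\Rightarrow$(i). A local ring $R$ with residue field $\mathbb C$ embeds in $\prod_nR/\fm^n$. So $|R|\le2^{\aleph_0}=\aleph_1$, and Theorem \ref{thmB} applies.
\end{proof}

\section{Some comments}

The rings of Theorem \ref{thmC} have dualizing complexes, so the obstruction cannot be seen from duality. They are not normal, and they have characteristic zero. We have not settled the following.

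\begin{ques}
Is there a normal excellent Henselian local ring which is not an image of a regular ring? Is there an example, normal or not, of positive residue characteristic?
\end{ques}

The ring $R_2$ is a complete intersection. So it does not decide the case which lies between Theorems A and B.

\begin{ques}
Is a Henselian local ring whose formal fibres are locally complete intersections a homomorphic image of a complete intersection?
\end{ques}

\end{document}
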